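\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist{nosep,leftmargin=2.2em}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\rea}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\title[Hastings--Levitov aggregation with feedback]{Hastings--Levitov aggregation with feedback:\\ the disc phase down to the particle scale, and infinite arms}
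\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Hastings--Levitov model HL$(\alpha)$ and the aggregate Loewner evolution ALE$(\alpha,\eta)$, with particle capacity $c$ and regularization $\sigma$. For HL$(\alpha)$ with $0<\alpha<2/3$, and for ALE$(0,\eta)$ with $0<\eta<1$, the cluster stays within $\eps$ of a disc when $\sigma$ is only a large constant times the particle size $\sqrt c$. With $c$ and $\sigma$ fixed, HL$(\alpha)$ grown from any seed almost surely has a circular limit shape if $0<\alpha\le1$. For each $\alpha>1$ it almost surely does not, once $\sigma$ is small. For $0<\alpha\le 1$ the particle tree has infinitely many ends. As $c\to0$ with $\sigma$ at least a small power of $c$, its harmonic measure paths converge to coalescing Brownian motions and it has $(\pi\sqrt{3\alpha/8}+o(1))c^{-1/4}$ infinite arms. The main tool is an inequality at outermost points of the cluster, which replaces linearization around the disc.
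\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Hastings and Levitov \cite{HL} proposed to model planar Laplacian growth by composing random conformal maps, one for each particle. In their family HL$(\alpha)$, the size of the next particle depends on the derivative of the current map, and $\alpha$ measures the strength of this feedback. The value $\alpha=2$ is an analogue of diffusion-limited aggregation (DLA). They predicted a transition at $\alpha=1$ from round to irregular clusters.

At $\alpha=0$ the maps are independent and much is known. Small particles fill a disc, and the branching structure is described by the Brownian web \cite{NT12}. Chen, Li, Procaccia and Zong \cite{CLPZ} recently proved convergence of the full collections of fingers and gaps, and found the limit law of the time after which only one arm grows.

With feedback, one usually evaluates the derivative at a distance $\sigma$ from the unit circle. The natural choice of $\sigma$ is the particle size \cite{JST}. Existing disc theorems \cite{JST,NST23,NST24} require $\sigma$ to be polynomially larger, so that the feedback is asymptotically constant along the boundary. Reaching the particle scale is posed as an open problem in \cite{JST} and in \cite[Section 1.4]{NST23}. These theorems also start from a disc and cover a bounded range of capacities.

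\smallskip
\textbf{Question 1:} \emph{Does the disc phase survive when the feedback acts at the particle scale? For which parameters does the disc attract every initial shape?}
\smallskip

The second question, also raised in \cite{JST}, concerns the tree inside the cluster.

\smallskip
\textbf{Question 2:} \emph{For which $\alpha$ does more than one arm survive, and how many do?}
\smallskip

We first define the model. Let $\mathbb D_0=\{|z|>1\}$. For $c>0$, let $F_c$ be the conformal map from $\mathbb D_0$ onto $\mathbb D_0$ minus a radial slit at $1$, given by
\begin{equation}\label{eq:slit}
(F_c(z)+1)^2/F_c(z)=e^c(z+1)^2/z .
\end{equation}
The slit has length about $2\sqrt c$. A \emph{seed} is a compact connected set $K_0$ with more than one point and connected complement. Let $\Phi_0:\mathbb D_0\to\CC\setminus K_0$ be conformal with $\Phi_0(\infty)=\infty$ and $\Phi_0'(\infty)>0$. Fix $\alpha\ge0$, $\eta\in\R$ and $c,\sigma>0$. Given the past $\F_n$, choose $\theta_{n+1}$ with density proportional to $|\Phi_n'(e^{\sigma+i\theta})|^{-\eta}$, and set
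\[
c_{n+1}=c\,|\Phi_n'(e^{\sigma+i\theta_{n+1}})|^{-\alpha},\qquad
\Phi_{n+1}(z)=\Phi_n\bigl(e^{i\theta_{n+1}}F_{c_{n+1}}(e^{-i\theta_{n+1}}z)\bigr).
\]
This is the model ALE$(\alpha,\eta)$ of \cite{STV}. The case $\eta=0$ is the regularized HL$(\alpha)$ of \cite{JST}, and $(\alpha,\eta)=(2,-1)$ is a continuum Eden model. We write
\[
\zeta=\alpha+\eta,\qquad K_n=\CC\setminus\Phi_n(\mathbb D_0),\qquad \tau_n=\log\Phi_n'(\infty).
\]
The closed disc of radius $r$ about $0$ is $B(r)$, and $d_H$ is the Hausdorff distance.

\subsection{Main results I: the shape}
The first theorem concerns small particles.

\begin{thm}\label{thm:particle}
Let $K_0=B(1)$, and assume that $0\le\alpha<1$, $\zeta>0$ and $\alpha+2\zeta<2$. For all $\eps,T>0$ there is $\Lambda<\infty$ such that, whenever
\[
\Lambda\sqrt c\le\sigma\le1/\Lambda,
\]
with probability at least $1-e^{-1/\sigma}$ we have
\[
d_H\bigl(K_n,B(e^{\tau_n})\bigr)\le\eps\qquad\text{for all $n$ with }\tau_n\le T .
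\]
If $\eta=0$, then on this event also $|e^{\tau_n}-(1+\alpha cn)^{1/\alpha}|\le\eps$ for these $n$.
\end{thm}

The hypothesis covers HL$(\alpha)$ for $0<\alpha<2/3$ and ALE$(0,\eta)$ for all $0<\eta<1$. In particular, these clusters converge to discs whenever $\sigma\to0$ and $\sigma/\sqrt c\to\infty$, however slowly.

The second theorem keeps $c$ and $\sigma$ fixed and assumes no relation between them. Set
\[
\zeta_c(\sigma)=\min_{k\ge2}\frac{k\,e^{k\sigma}}{k-1},\qquad\text{so that }\zeta_c(\sigma)=1+2\sqrt\sigma+O(\sigma)\text{ as }\sigma\downarrow0 .
\]

\begin{thm}\label{thm:long}
Fix $\alpha,c,\sigma>0$ and any seed.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $0<\zeta\le1$, then almost surely $(\alpha cn)^{-1/\alpha}K_n\to B(1)$ in the Hausdorff metric.
\item If $\zeta>\zeta_c(\sigma)$, then there is $\delta=\delta(\alpha,\eta,\sigma)>0$ such that almost surely
\[
\limsup_{n\to\infty}\ \inf_{B\text{ a closed disc}}d_H(e^{-\tau_n}K_n,B)\ge\delta .
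\]
\end{enumerate}
\end{thm}

Thus, for $\alpha>0$, regularized HL$(\alpha)$ has a circular limit shape for every $\sigma>0$ if and only if $\alpha\le1$. Part (i) includes the Eden model. Part (ii) includes the DLA value $\alpha=2$, $\eta=0$ whenever $\sigma\le0.1$.

\subsection{Main results II: the arms}
Declare each particle to be a child of the particle, or the seed, to which it attaches. This defines the \emph{particle tree}. An \emph{arm} is a child of the seed together with its descendants. Let $N$ be the number of infinite arms. A \emph{harmonic measure path} follows the angle $X_n$ that corresponds under $\Phi_n$ to a fixed boundary point; see \eqref{eq:path}. Put
\[
v(t)=\frac{32}{3\pi\alpha}\bigl(1-(1+\alpha t)^{-1/2}\bigr).
\]

\begin{thm}\label{thm:arms}
Let $\alpha>0$ and $0<\zeta\le1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For all $c,\sigma>0$ and every seed, the particle tree is almost surely locally finite and has infinitely many ends.
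\end{enumerate}
There is $q_0=q_0(\alpha,\eta)>0$ such that the following hold for $K_0=B(1)$, as $c\to0$ with $\sigma\ge c^{q_0}$.
\begin{enumerate}[label=\textup{(\roman*)},start=2]
\item There is an adapted sequence of angles $Y_n$, with $\sup_n|Y_n|\to0$ in probability, which has the following property. Given finitely many $(x_i,t_i)\in\R\times[0,\infty)$, start a harmonic measure path $X^i$ at time $\lfloor t_i/c\rfloor$ from $Y_{\lfloor t_i/c\rfloor}+c^{1/4}x_i$. Then the processes $c^{-1/4}(X^i-Y)_{\lfloor t/c\rfloor}$ converge jointly in law to coalescing Brownian motions started from the points $(x_i,t_i)$ and run with the clock $v(t)$.
\item $c^{1/4}N\to\pi\sqrt{3\alpha/8}$ in probability.
\end{enumerate}
\end{thm}

For $\alpha>0$ the Brownian web therefore runs only for the finite time $v(\infty)$, and no arm dominates. The constant in (iii) is $2\pi$ times the density $(\pi v(\infty))^{-1/2}$ of the web at that time.

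\subsection{Proof strategy}
\mbox{}

\noindent\textbf{The shape.} Without noise and regularization, the boundary moves with normal speed $|\Phi'|^{1-\zeta}$. At a point of maximal modulus $R$ we have $|\Phi'|\le R$. So for $\zeta\le1$ the outer radius grows no faster than that of a disc. By Jensen's inequality the capacity grows at least that fast, and together these facts force roundness. Regularization changes the speed to $|\Phi'(e^{i\theta})|\,|\Phi'(e^{\sigma+i\theta})|^{-\zeta}$. The argument survives because, at an outermost point, the derivative is essentially smallest on the boundary itself (Lemmas~\ref{lem:linear} and~\ref{lem:outer}). This holds however rough the cluster is.

At the particle scale the noise cannot be controlled uniformly. We trace the outermost point backwards in time through a chain of locally outermost points. Each link obeys the speed limit, unless a local martingale makes a large deviation. A Peierls argument shows that no chain has many such links.

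For instability we run two independent copies of the process from the same state, and show that with probability bounded below they do not both stay near the disc.

\smallskip
\noindent\textbf{The arms.} A quantitative form of Theorem~\ref{thm:long}(i) makes the drift of harmonic measure paths summable in $C^1$. The harmonic measure of an arc is then nearly a martingale. A cubic test function controls it down to arbitrarily small arcs, and this gives the expected number of infinite arms.

\subsection{Related work and key contributions}
The closest work is that of Norris, Silvestri and Turner \cite{NST23,NST24}. By linearizing around the disc, they obtain the disc limit for $\zeta<1$ and $\sigma\ge c^{1/2-\eps}$, and for $\zeta=1$ and $\sigma\ge c^{1/5-\eps}$. They also identify the fluctuations under stronger regularization, and observe that the linearized equation is unstable for $\zeta>1$. Theorem~\ref{thm:particle} reaches $\sigma\asymp\sqrt c$, where a single particle changes the feedback by an amount that does not vanish with $c$.

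For fixed particle size, Rohde and Zinsmeister \cite{RZ} proved growth estimates for a different regularization. Liddle and Turner \cite{LT} proved convergence to a disc for $0<\alpha<2$ when $\sigma=\infty$, in which case the capacities are deterministic. Sola, Turner and Viklund \cite{STV} obtained a slit as the small-particle limit for $\eta>1$ and $\sigma$ far below the particle size. Theorem~\ref{thm:long} gives global stability and nonlinear instability in a single model with feedback.

Johansson Viklund, Sola and Turner \cite{JST} found a stopped Brownian web for $\sigma\gg(\log1/c)^{-1/2}$ and $\alpha$ of order $\sqrt c$, and interpreted it in terms of infinite branches. Theorem~\ref{thm:arms} treats fixed $\alpha$ and counts the branches themselves.

We use several known ideas. Lemma~\ref{lem:linear} is a variant of the boundary lemmas of Julia and Hopf. The choice of locally outermost points follows Ekeland's variational principle \cite{Ek}. The counting of chains is in the spirit of \cite{Kes,CGGK}. Theorem~\ref{thm:long}(ii) is an infinite-dimensional case of the avoidance of unstable equilibria by stochastic approximations \cite{Pem}. Polynomial test functions for gaps are used in \cite{CLPZ}.

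Some questions remain open. For fixed $\sigma/\sqrt c$, Theorem~\ref{thm:particle} gives closeness to a disc but not convergence. It does not cover HL$(\alpha)$ for $2/3\le\alpha\le1$. In Theorem~\ref{thm:long} the slits eventually become much shorter than $\sigma$. We do not treat $1<\zeta\le\zeta_c(\sigma)$, and we do not show that $\delta$ is bounded below as $\sigma\to0$.

\subsection{Structure of the paper}
Section~\ref{S.prelim} contains the deterministic estimates. Sections~\ref{S.particle}, \ref{S.long} and~\ref{S.arms} prove Theorems~\ref{thm:particle}, \ref{thm:long} and~\ref{thm:arms}, respectively. The last two sections do not use Section~\ref{S.particle}.

\medskip
\noindent\textbf{Convention.} We write $\av g=\frac1{2\pi}\int_{-\pi}^\pi g(\theta)\,d\theta$. Differences of angles are taken in $[-\pi,\pi]$ unless they are lengths of arcs. Translating the seed does not affect the dynamics, so we assume $0\in K_0$.

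\section{Conformal preliminaries}\label{S.prelim}
In this section we fix coordinates and prove the inequalities at outermost points. All constants are absolute.

\subsection{Logarithmic coordinates}
For $\rea x>0$ let $f_n(x)=\log\Phi_n(e^x)$, with $f_n(x)-x\to\tau_n$ as $\rea x\to\infty$. This is a conformal map onto $\Omega_n=\{w:e^w\notin K_n\}$. Put $G_n=\rea f_n^{-1}$ on $\Omega_n$ and $G_n=0$ elsewhere, and let $d_n(w)$ be the distance from $w$ to $\CC\setminus\Omega_n$. Both $G_n$ and $d_n$ decrease with $n$.

We use the following classical distortion bounds \cite{Pom}, in which $w=f_n(x)$:
\begin{gather}
\frac{d_n(w)}{2G_n(w)}\le|f_n'(x)|\le\frac{2d_n(w)}{G_n(w)},\qquad
\Bigl|\frac{f_n''(x)}{f_n'(x)}\Bigr|+\bigl|\partial_x\log\Phi_n'(e^x)\bigr|\le\frac C{\rea x},\label{eq:koebe}\\
|\Phi_n(z)|\le4e^{\tau_n}|z|,\qquad|\log\Phi_n'(z)-\tau_n|\le-\log(1-|z|^{-2}).\label{eq:sigma}
\end{gather}
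If $\psi$ is univalent on the right half-plane, then $|t\psi''(t)/\psi'(t)+1|\le2$ for $t>0$, so $t/|\psi'(t)|$ is non-decreasing. We apply this to $f_n$, and to $\Phi_n$ on half-planes tangent to the unit circle. With \eqref{eq:koebe} and \eqref{eq:sigma} it gives
\begin{gather}
d_n\ge C^{-1}\min(G_n,G_n^2),\label{eq:beurling}\\
|\Phi_n'(e^{\sigma+i\theta})|\ge\frac{\sigma}{Ct}\,|\Phi_n'(e^{t+i\theta_0})|\qquad\text{if }\sigma\le t\le\pi,\ |\theta-\theta_0|\le t.\label{eq:down}
\end{gather}

Let $p(z)=(z+1)/(z-1)$ and
\[
P_t(\theta)=\rea p(e^{t+i\theta})=\frac{\sinh t}{\cosh t-\cos\theta},\qquad S(\theta)=\frac1{1-\cos\theta}.
\]
By \eqref{eq:slit}, $f_{n+1}^{-1}(w)$ is obtained from $f_n^{-1}(w)$ by solving
\begin{equation}\label{eq:loewner}
\dot x=-p(e^{x-i\theta_{n+1}})
\end{equation}
for a time $c_{n+1}$.

Let $R_n=\max_{z\in K_n}|z|$. We measure the lack of roundness by
\[
\rho_n=\rho_n(0)=\log R_n-\tau_n,\qquad\rho_n(s)=\max_{\rea x=s}\rea f_n(x)-s-\tau_n\quad(s>0).
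\]
By the maximum principle, $0\le\rho_n(s)\le\rho_n\le\log4$, and $s+\rho_n(s)$ increases with $s$. The Borel--Carath\'eodory inequality gives
\begin{equation}\label{eq:BC}
|f_n(x)-x-\tau_n|\le2\rho_n/\rea x .
\end{equation}

\begin{lemma}\label{lem:round}
For every $\eps>0$ there is $\eps'>0$ with the following property. If $\rho_n\le\eps'$, then $K_n\subset B((1+\eps)e^{\tau_n})$, and each point of $\partial B(e^{\tau_n})$ is within $\eps e^{\tau_n}$ of $K_n$.
\end{lemma}
\begin{proof}
The inclusion is clear. If the second claim fails, then a rotation of $e^{-\tau_n}K_n$, which has logarithmic capacity $1$, lies in $B(e^{\eps'})\setminus\{|z-1|<\eps\}$. For small $\eps'$ this set has capacity less than $1$.
\end{proof}

Since $K_n$ increases, applying the lemma at earlier times as well shows that $K_n$ is close to the whole disc $B(e^{\tau_n})$, provided the increments of $\tau_n$ are small.

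\subsection{Outermost points}
We drop the index $n$. Given $x$ with $\rea x=s>0$, set
\[
V(\theta)=\rea f(x)-\tfrac12\bigl(\rea f(x+i\theta)+\rea f(x-i\theta)\bigr),
\]
and let $V_-$ be its negative part.

\begin{lemma}\label{lem:linear}
We have $\rea f'(x)\le1+\av{SV_-}$, and $\rea f'(x+t)\ge\rea f'(x)-2\av{SV_-}$ for all $t>0$.
\end{lemma}
\begin{proof}
The Poisson formula gives $\rea f(x+t)=\rea f(x)+t-\av{P_tV}$. We have
\[
\partial_tP_t=\frac{1-\cosh t\cos\theta}{(\cosh t-\cos\theta)^2},\qquad|\partial_tP_t|\le\frac1{\cosh t-\cos\theta}\le S,
\]
and $\partial_tP_t\to S$ as $t\downarrow0$. Since $V(\theta)=O(\theta^2)$, dominated convergence yields
\begin{equation}\label{eq:linear}
\rea f'(x)=1-\av{SV},\qquad\rea f'(x+t)=\rea f'(x)+\av{(S-\partial_tP_t)V}.
\end{equation}
Both claims follow, as $0\le S-\partial_tP_t\le2S$.
\end{proof}

At an exact maximum we can pass from $f'$ to $\Phi'$ without any error term.

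\begin{lemma}\label{lem:outer}
Suppose that $x$ maximizes $\rea f$ on the line $\rea x=s$. Then $a:=f'(x)\in(0,1]$, and
\[
|\Phi'(e^{x+t})|\ge a\,e^{\tau+\rho(s)/2}\qquad\text{for all }t>0 .
\]
\end{lemma}
\begin{proof}
The derivative $a$ is real by maximality. It is positive because $f(\{\rea x>s\})$ contains the half-plane to the right of $f(x)$. Here $V\ge0$ and $\av V=\rho(s)$, and \eqref{eq:linear} gives $\av{SV}=1-a\ge0$. With $z=e^{t+i\theta}$,
\[
\partial_tP_t+P_t-1=-2\rea\frac1{(z-1)^2}\le2\Bigl(\im\frac1{z-1}\Bigr)^2=\frac{\sin^2\theta}{2(\cosh t-\cos\theta)^2}\le S-\frac12 .
\]
Hence $(P_t-\frac12)_+\le S-\partial_tP_t$. Also $(P_t-\frac12)_+\le S$, because $P_t\le\max(1,S)$ and $S\ge\frac12$. So $y=\av{(P_t-\frac12)_+V}$ satisfies $y\le1-a$ and
\[
\rea f'(x+t)\ge a+y\ge\frac a{1-y}\ge ae^y .
\]
Finally, $|\Phi'(e^{x+t})|=|f'(x+t)|e^{\tau+\rho(s)-\av{P_tV}}$ and $\av{P_tV}\le y+\rho(s)/2$.
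\end{proof}

\section{Regularization at the particle scale}\label{S.particle}
In this section we prove Theorem~\ref{thm:particle}. We consider only times $n$ with $\tau_n\le T$. Constants $C$, and those implied by $O(\cdot)$, depend on $\alpha,\eta,T$. Constants $C_\eps$ may also depend on $\eps$. We use parameters
\[
\eps,\quad a_1,\quad\delta,\quad a_0,\quad1/\Lambda,
\]
each chosen sufficiently small in terms of the preceding ones.

Define a clock by $t_0=0$ and $t_{n+1}-t_n=c/\av{|\Phi_n'(e^{\sigma+i\cdot})|^{-\eta}}$. For bounded $g$,
\begin{equation}\label{eq:clock}
\E[c_{n+1}g(\theta_{n+1})\mid\F_n]=(t_{n+1}-t_n)\av{g\,|\Phi_n'(e^{\sigma+i\cdot})|^{-\zeta}}.
\end{equation}
Our goal is the following estimate, which we prove at the end of the section.

\begin{proposition}\label{prop:sandwich}
With probability at least $1-e^{-1/\sigma}$, for all $n$ with $\tau_n\le T$,
\[
1+\zeta t_n-C\eps\le e^{\zeta\tau_n}\le R_n^\zeta\le1+\zeta t_n+C\eps .
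\]
\end{proposition}

\subsection{Exposed points}
Set $s=\eps^2\sigma$ and
\[
b=\max\Bigl(0,\frac{2\zeta-1}{1-\zeta}\Bigr),\qquad\nu=2-\alpha(2+b).
\]
The hypotheses of Theorem~\ref{thm:particle} give
\begin{equation}\label{eq:exponents}
\zeta<1,\qquad\nu>0,\qquad(1+b)(1-\zeta)\ge\zeta .
\end{equation}
For $\ell\ge s$ let $r(\ell)=a_0s(\ell/s)^{-b}$ and $\kappa(\ell)=\Lambda^{-1}(\ell/s)^{-\nu}$. We thicken the cluster to
\[
A_n=\{G_n\le s\}\cup\{G_n>s,\ d_n\le r(G_n)\}.
\]
The second set covers sharp tips, near which particles can be large. The sets $A_n$ are closed, $2\pi i$-periodic and increasing. By \eqref{eq:beurling} and \eqref{eq:sigma}, there is an absolute constant $C_1$ such that
\begin{equation}\label{eq:An}
G_n(w)\le C_1\sqrt s\quad\text{and}\quad\rea w\le H:=T+3\qquad(w\in A_n).
\end{equation}
Let $\varphi(y)=s\log(1+y/s)$. This function is increasing and subadditive, and $\varphi(y)\le y$.

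\begin{definition}
A point $w\in A_n$ is \emph{exposed at time $n$} if $\rea(\omega-w)\le\delta\varphi(|\omega-w|)$ for all $\omega\in A_n$.
\end{definition}

If $w$ is exposed at time $n$, then the cone $\mathcal C_w=\{\omega:\rea(\omega-w)>\delta|\omega-w|\}$ misses $A_n$. In particular $w\in\partial A_n$. By monotonicity,
\begin{equation}\label{eq:earlier}
\mathcal C_w\subset\Omega_j,\qquad G_j(w)\ge s,\qquad d_j(w)\ge r(G_j(w))\qquad\text{for all }j\le n .
\end{equation}
The next lemma shows that, up to time $n$, every possible particle has a small effect near $w$.

\begin{lemma}\label{lem:size}
Let $w$ be exposed at time $n$, and let $j\le n$. Suppose that $f_j^{-1}(w)=\ell+i\theta_0$ with $\ell\le1$, and put $a=|f_j'(\ell+i\theta_0)|$. Then
\begin{equation}\label{eq:crude}
I_j(w):=\av{P_\ell(\cdot-\theta_0)|\Phi_j'(e^{\sigma+i\cdot})|^{-\zeta}}\le C_\eps a^{-\zeta}(\ell/s)^\zeta .
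\end{equation}
Moreover, let $|\omega-w|\le\delta^2d_j(w)$. For every possible value of $\theta_{j+1}$,
\begin{equation}\label{eq:decrement}
G_j(\omega)-G_{j+1}(\omega)=(1+O(\delta^2))\,c_{j+1}P_\ell(\theta_{j+1}-\theta_0)\le\tfrac1{10}\kappa(\ell)\ell .
\end{equation}
\end{lemma}
\begin{proof}
Write $d=d_j(w)$. By \eqref{eq:earlier}, $d_j(w+y)\asymp d+y$ for $y\ge0$. The cone has half-angle $\arccos\delta\ge\pi/(2+2\delta)$. Harnack's inequality, in the disc of radius $d$ about $w$ and in the cone, gives
\[
G_j(w+y)\le C\ell(1+y/d)^{1+\delta}.
\]
The hyperbolic density of $\Omega_j$ is comparable to $1/d_j$, and $d_j(\omega)\le d+|\omega-w|$ for all $\omega$. So the ray $w+[0,\infty)$, parametrized by $\log(1+y/d)$, is a quasi-geodesic with absolute constants. A quasi-geodesic ray in the hyperbolic plane is within bounded Hausdorff distance of the geodesic ray with the same endpoints \cite[Chapter III.H]{BH}. Hence, for each $t\ge\ell$, the point $f_j(t+i\theta_0)$ is within bounded hyperbolic distance of some $w+y$. For this $y$ we have $G_j(w+y)\asymp t$, and \eqref{eq:koebe} gives
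\[
|f_j'(t+i\theta_0)|\ge\frac{d+y}{Ct}\ge C^{-1}a(\ell/t)^\delta .
\]

Given $\theta$, take $t=\max(\ell,|\theta-\theta_0|)$. Since $\rea f_j\ge0$, the same lower bound holds for $|\Phi_j'(e^{t+i\theta_0})|$. Use \eqref{eq:down} if $t\ge\sigma$, and \eqref{eq:koebe} if $s\le t<\sigma$. We get
\[
|\Phi_j'(e^{\sigma+i\theta})|\ge C_\eps^{-1}a\,(s/\ell)(\ell/t)^{1+\delta}.
\]
Since $P_\ell(\theta-\theta_0)\asymp\ell/t^2$ and $\zeta(1+\delta)\le(1+\zeta)/2<1$, integration gives \eqref{eq:crude}.

By \eqref{eq:koebe} and \eqref{eq:earlier}, $a\ge\frac12a_0(\ell/s)^{-1-b}$. So if $\theta_{j+1}=\theta$, then
\[
\frac{c_{j+1}}{t^2}\le C_\eps\frac{c}{\ell^2}\Bigl(\frac\ell{as}\Bigr)^{\alpha}\le C_\eps a_0^{-\alpha}\Lambda^{-2}(\ell/s)^{-\nu}\le\Lambda^{-1/2}\kappa(\ell).
\]
By distortion, $f_j^{-1}(\omega)=\ell+i\theta_0+O(\delta^2\ell)$. The flow \eqref{eq:loewner} moves this point by $O(t/\Lambda)$, and changes its real part by a factor $1+O(1/\Lambda)$. So throughout the flow the real part decreases at rate $(1+O(\delta^2))P_\ell(\theta-\theta_0)$. This proves \eqref{eq:decrement}.
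\end{proof}

\subsection{One step backwards}
A \emph{passage} is a pair $(\omega,\ell)$, where $\ell=s(1+\delta^2)^k$ for some integer $k\ge0$ and $\omega\in\delta^2r(\ell)(\Z+i\Z)$. Its \emph{time interval} is
\[
J=\{j:\ell<G_j(\omega)\le(1+\delta)\ell\}=[m,m'),
\]
where $m\le m'$ are stopping times. Put $\xi_j=\min\{G_j(\omega)-G_{j+1}(\omega),\kappa(\ell)\ell\}$. The passage is \emph{fast} if $m'<\infty$ and
\[
\sum_{j\in J}\bigl(\xi_j-(1+\eps)\E[\xi_j\mid\F_j]\bigr)>\eps\delta\ell .
\]
Multiply the partial sums by $\eps/(2\kappa(\ell)\ell)$ and exponentiate. Since $e^{\eps/2}-1\le(1+\eps)\eps/2$, the result is a supermartingale. Hence
\begin{equation}\label{eq:fast}
\P\bigl((\omega,\ell)\text{ is fast}\mid\F_m\bigr)\le\exp\bigl(-\eps^2\delta/(2\kappa(\ell))\bigr).
\end{equation}

The following speed limit holds for every realization of the process.

\begin{lemma}\label{lem:step}
Let $w$ be exposed at time $n$, with $\rea w>2C_1\sqrt s$. Then there is a passage $(\omega,\ell)$ with $|\omega-w|\le s$ whose time interval satisfies $m<m'\le n$, and there is $w^*\in A_m$ with $|w-w^*|\le s$, such that either the passage is fast or
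\begin{equation}\label{eq:speed}
|w-w^*|\le(1+C\eps)e^{-\zeta\rea w}(t_n-t_m).
\end{equation}
\end{lemma}
\begin{proof}
Write $f_j^{-1}(w)=\ell_j+i\vartheta_j$ for $j\le n$, and let $a=|f_n'(\ell_n+i\vartheta_n)|$.

\smallskip
\noindent\textbf{Step 1: the passage.} Let $\ell$ be the smallest number of the form $s(1+\delta^2)^k$ that is at least $(1+3\delta^2)\ell_n$. Let $\omega$ be a point of the corresponding lattice nearest to $w$. Then $|\omega-w|\le\delta^2r(\ell)\le\delta^2\min(s,d_n(w))$. By Harnack's inequality, $|G_j(\omega)/\ell_j-1|\le3\delta^2$ for all $j\le n$. Thus $m'\le n$. Also $m\ge1$, because $\ell_0=\rea w>2\ell_n$.

Every particle has capacity at most $Cc\sigma^{-\alpha}$ by \eqref{eq:sigma}. Since $\ell_m\le C\sqrt s$, \eqref{eq:loewner} shows that $\ell_{m-1}\le1$. So Lemma~\ref{lem:size} applies for $m-1\le j\le n$. It shows that $m<m'$, that the truncation in $\xi_j$ is inactive for $j\in J$, and that
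\[
\ell_m=(1+\delta+O(\delta^2))\ell_n,\qquad\sum_{j\in J}\xi_j\ge(\delta-C\delta^2)\ell .
\]
If the passage is not fast, then \eqref{eq:clock} and \eqref{eq:decrement} give
\begin{equation}\label{eq:duration}
\delta\ell_n\le(1+C\eps)(t_n-t_m)\max_{m\le j\le n}I_j(w).
\end{equation}

For $m\le j\le n$, the function $G_j-G_n$ is non-negative and harmonic in the disc of radius $d_n(w)$ about $w$. Its value at $w$ is at most $2\delta\ell_n$. So its gradient at $w$ has modulus at most $4\delta\ell_n/d_n(w)\le8\delta|\nabla G_n(w)|$. It follows that
\begin{equation}\label{eq:frozen}
f_j'(\ell_j+i\vartheta_j)=(1+O(\delta))f_n'(\ell_n+i\vartheta_n),\qquad m\le j\le n.
\end{equation}
In particular, $I_j(w)\le C_\eps a^{-\zeta}(\ell_n/s)^\zeta$ by \eqref{eq:crude}.

\smallskip
\noindent\textbf{Step 2: the case $\ell_n>s$.} Here $d_n(w)=r(\ell_n)$, so $a\le2a_0(\ell_n/s)^{-1-b}$. Let $w^*$ be a point of $\CC\setminus\Omega_m$ nearest to $w$. By \eqref{eq:koebe} and \eqref{eq:frozen}, $|w-w^*|\le3a\ell_n\le s$. If the passage is not fast, then \eqref{eq:duration} and \eqref{eq:exponents} give
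\[
\frac{|w-w^*|}{t_n-t_m}\le C_\eps\delta^{-1}a^{1-\zeta}(\ell_n/s)^\zeta\le C_\eps\delta^{-1}a_0^{1-\zeta}\le e^{-H},
\]
by the choice of $a_0$. This implies \eqref{eq:speed}.

\smallskip
\noindent\textbf{Step 3: the case $\ell_n=s$.} Since $G_n>s$ on $\mathcal C_w$, the vector $\nabla G_n(w)$ makes an angle $O(\delta)$ with the positive real axis. Put $x_j=s+i\vartheta_j$. By \eqref{eq:frozen} and \eqref{eq:koebe}, for $m\le j\le n$,
\[
f_j'(x_j)=a(1+O(\delta)),\qquad|f_j(x_j)-w|\le(1+C\delta)\delta sa .
\]
We apply Lemma~\ref{lem:linear} to $f_j$ at $x_j$. The point $f_j(x_j+i\theta)$ lies in $A_n$. By the growth theorem for univalent maps, it is within $Cas(1+|\theta|/s)^C$ of $w$. Since $w$ is exposed,
\[
V_-(\theta)\le C\delta(1+a)s\log(2+|\theta|/s).
\]
Also $|V(\theta)|\le Ca\theta^2/s$ for $|\theta|\le s$, by \eqref{eq:koebe}. Splitting the integral at $|\theta|=\sqrt\delta\,s$ gives $\av{SV_-}\le C(1+a)\sqrt\delta$. Therefore
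\begin{equation}\label{eq:julia}
a\le1+C\sqrt\delta,\qquad\rea f_j'(t+i\vartheta_j)\ge a-C\sqrt\delta\quad\text{for all }t\ge s .
\end{equation}
Take $w^*=f_m(x_m)\in A_m$, so that $|w-w^*|\le(1+C\delta)\delta sa\le s$. By \eqref{eq:duration}, it remains to show that
\begin{equation}\label{eq:aI}
aI_j(w)\le(1+C\eps)e^{-\zeta\rea w},\qquad m\le j\le n.
\end{equation}

If $a<a_1$, then $aI_j(w)\le C_\eps a_1^{1-\zeta}\le e^{-H}$ by the choice of $a_1$. Now let $a\ge a_1$. By the choice of $\delta$, \eqref{eq:julia} gives $\rea f_j'(t+i\vartheta_j)\ge(1-\eps)a$. In particular $\rea f_j$ increases along this ray, so
\[
|\Phi_j'(e^{t+i\vartheta_j})|\ge(1-\eps)a\,e^{\rea w-t},\qquad t\ge\sigma .
\]
Put $\mu=(ae^{\rea w})^{-\zeta}$. By \eqref{eq:koebe} and \eqref{eq:down}, $|\Phi_j'(e^{\sigma+i\theta})|^{-\zeta}$ is at most $(1+C\eps)\mu$ for $|\theta-\vartheta_j|\le\eps\sigma$, and at most $C\mu(1+|\theta-\vartheta_j|/\sigma)^\zeta$ for all $\theta$. Since $\zeta<1$ and $s=\eps^2\sigma$,
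\[
I_j(w)\le(1+C\eps)\mu+C\mu\int_{\eps\sigma}^\infty\frac s{\theta^2}(1+\theta/\sigma)^\zeta\,d\theta\le(1+C\eps)\mu .
\]
As $a^{1-\zeta}\le1+\eps$ by \eqref{eq:julia}, this proves \eqref{eq:aI}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:particle}}

\begin{proof}[Proof of Proposition~\ref{prop:sandwich}]
The middle inequality is $\rho_n\ge0$.

\smallskip
\noindent\textbf{Step 1: the capacity.} Let $\chi_j=e^{\zeta\tau_j}c_{j+1}$. By convexity, $e^{\zeta\tau_n}\ge1+\zeta\sum_{j<n}\chi_j$. The mean of $\log|\Phi_j'(e^{\sigma+i\cdot})|$ is $\tau_j$. So \eqref{eq:clock} and Jensen's inequality give $\E[\chi_j\mid\F_j]\ge t_{j+1}-t_j$. While $\tau_j\le T$ we have $0\le\chi_j\le\bar\chi:=C\sigma/\Lambda^2$, and
\[
\exp\Bigl(\frac\eps{\bar\chi}\sum_{j<n}\bigl((1-\eps)\E[\chi_j\mid\F_j]-\chi_j\bigr)\Bigr)
\]
is a supermartingale. Thus, outside an event of probability $e^{-\eps^2/\bar\chi}\le\frac12e^{-1/\sigma}$, we have $\sum_{j<n}\chi_j\ge(1-\eps)t_n-\eps$ whenever $\tau_n\le T$. This gives $t_n\le C$ and the first inequality. We work outside the exceptional event from now on.

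\smallskip
\noindent\textbf{Step 2: the chain.} Let $n_0=n$, and let $w_0$ maximize $\rea w$ on $A_n$, with $|\im w_0|\le\pi$. This point is exposed. Suppose that $w_i$ is exposed at time $n_i$ and $\rea w_i>2C_1\sqrt s$. Lemma~\ref{lem:step} gives a passage, a time $n_{i+1}=m<n_i$ and a point $w_i^*$. Choose $w_{i+1}$ to maximize
\[
\omega\mapsto\rea\omega-\delta\varphi(|\omega-w_i^*|)\qquad\text{on }A_{n_{i+1}} .
\]
By subadditivity of $\varphi$, the point $w_{i+1}$ is exposed at time $n_{i+1}$. The times decrease, so the construction ends at some $w_I$ with $\rea w_I\le2C_1\sqrt s$. With $l_i=|w_i-w_i^*|$, maximality gives
\begin{equation}\label{eq:link}
\rea w_i-\rea w_{i+1}+\delta\varphi(|w_{i+1}-w_i^*|)\le l_i .
\end{equation}
Let $M$ be the number of fast passages used. By convexity, \eqref{eq:link} and \eqref{eq:speed},
\[
R_n^\zeta\le e^{\zeta\rea w_0}\le e^{\zeta\rea w_I}+\zeta\sum_{i<I}e^{\zeta\rea w_i}l_i\le1+\zeta t_n+C\eps+CMs .
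\]
It remains to show that, with probability at least $1-\frac12e^{-1/\sigma}$, no such chain has $M\ge\eps/s$.

\smallskip
\noindent\textbf{Step 3: counting chains.} Sum \eqref{eq:link} and use $\rea w_I\le\rea w_0$. We obtain
\[
\sum_{i<I}\varphi(|w_{i+1}-w_i|)\le\frac2\delta\sum_{i<I}l_i\le\frac C\delta(1+Ms).
\]
Suppose that $M\ge\eps/s$. List the fast passages along the chain as $(\omega_k,\ell^{(k)})$, $1\le k\le M$, and put $\omega_0=0$. Their time intervals are disjoint and occur in reverse order. By subadditivity,
\begin{equation}\label{eq:short}
\sum_{k=1}^M\log\bigl(1+|\omega_k-\omega_{k-1}|/s\bigr)\le C_2M,
\end{equation}
where $C_2$ depends on $\eps$ and $\delta$ but not on $\Lambda$, $\sigma$ or $c$.

Fix a deterministic list of $M$ passages. By successive conditioning, the probability that they are all fast, with time intervals so ordered, is at most the product of the bounds \eqref{eq:fast}. Define
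\begin{align*}
q&=\sup_{\omega'\in\CC}\sum_{(\omega,\ell)}(1+|\omega-\omega'|/s)^{-3}e^{-\eps^2\delta/(2\kappa(\ell))}\\
&\le\frac C{\delta^4a_0^2}\sum_{k\ge0}(1+\delta^2)^{2bk}\exp\Bigl(-\frac{\eps^2\delta\Lambda}2(1+\delta^2)^{\nu k}\Bigr).
\end{align*}
Since $\nu>0$, the right side tends to $0$ as $\Lambda\to\infty$. The indicator of \eqref{eq:short} is at most $e^{3C_2M}\prod_k(1+|\omega_k-\omega_{k-1}|/s)^{-3}$. A union bound over lists therefore gives a total probability of at most
\[
\sum_{M\ge\eps/s}(qe^{3C_2})^M\le\tfrac12e^{-1/\sigma}
\]
for large $\Lambda$. This bound covers all $n$ at once.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:particle}]
On the event of Proposition~\ref{prop:sandwich}, $\rho_n\le C\eps$ whenever $\tau_n\le T$. The increments of $\tau_n$ are at most $C\sigma$. Lemma~\ref{lem:round} and the observation after it give the first claim, after decreasing $\eps$. If $\eta=0$, then $t_n=cn$ and $\zeta=\alpha$, which gives the second claim.
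\end{proof}

\section{The long-time transition}\label{S.long}
In this section we prove Theorem~\ref{thm:long}. From now on $\alpha>0$. Put
\[
h_n=\log\Phi_n'-\tau_n,\qquad u_n(\theta)=\rea h_n(e^{\sigma+i\theta}),\qquad\gamma_n=ce^{-\alpha\tau_n}.
\]
Then $\av{u_n}=0$ and $c_{n+1}=\gamma_ne^{-\alpha u_n(\theta_{n+1})}$. By \eqref{eq:sigma}, $u_n$ is bounded in terms of $\sigma$ alone. Hence $\gamma_n\to0$, and
\begin{equation}\label{eq:gamma}
\gamma_{n+1}^{-1}-\gamma_n^{-1}=\alpha e^{-\alpha u_n(\theta_{n+1})}(1+O(c_{n+1})).
\end{equation}

\subsection{Global stability}
Let $\sigma_0=\min(\sigma,1/2)$. We write $A\lesssim B$ if $A\le\sigma_0^{-C}B$ for some $C=C(\alpha,\eta)$.

\begin{proposition}\label{prop:global}
Let $0<\zeta\le1$. There are $C,\kappa>0$, depending only on $\alpha,\eta$, with the following property. If $\tau_0=0$, $c\le\sigma_0^C$ and $\lambda=\sigma_0^C$, then
\[
\E\sup_{n\ge0}(1+cn)^\lambda\rho_n\lesssim\rho_0+c^\kappa .
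\]
\end{proposition}
\begin{proof}
Let $e_n=c/(1+cn)$. By \eqref{eq:gamma}, $e_n\lesssim\gamma_n\lesssim e_n$. Fix $n$, and let $n'=n+\lceil e_n^{-1/2}\rceil$ and $s=e_n^\kappa$, with $\kappa$ small and chosen below. We may assume $s<\sigma_0$. For $n\le j\le n'$ put
\[
U_j(\theta)=\rea f_j(s+i\theta)-s-\tau_j,\qquad\mu_j=e^{-\zeta u_j}.
\]
By \eqref{eq:BC}, each derivative of $f_j$ is bounded on $\{\rea x\ge s/2\}$ by a power of $1/s$. Below, $C_0$ is a large absolute exponent. By \eqref{eq:loewner} and Taylor's formula,
\[
U_{j+1}(\theta)-U_j(\theta)=c_{j+1}\Bigl(\rea\bigl[f_j'(s+i\theta)p(e^{s+i\theta-i\theta_{j+1}})\bigr]-1\Bigr),
\]
up to an error $\lesssim e_n^2s^{-C_0}$. The conditional mean of the right side is $\gamma_j\av{e^{-\eta u_j}}^{-1}\mathcal B_j(\theta)$, where
\[
\mathcal B_j(\theta)=\rea\bigl[f_j'(s+i\theta)\av{p(e^{s+i\theta-i\cdot})\mu_j}\bigr]-\av{\mu_j}.
\]
In the same way, $\|\mathcal B_j-\mathcal B_{n'}\|_\infty\lesssim e_n^{1/2}s^{-C_0}$. The martingale differences have $C^1$ norm $\lesssim e_ns^{-C_0}$. By orthogonality in the Sobolev space $H^1$, their sum over $[n,n')$ has expected supremum norm $\lesssim e_n^{3/4}s^{-C_0}$. Choose $\kappa=1/(4C_0+4)$. Then
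\begin{equation}\label{eq:block}
U_{n'}=U_n+\Theta\,\mathcal B_{n'}+\mathcal E,\qquad e_n^{1/2}\lesssim\Theta\lesssim e_n^{1/2},\qquad\E\|\mathcal E\|_\infty\lesssim e_n^{1/2+\kappa},
\end{equation}
where $\Theta=\sum_{n\le j<n'}\gamma_j\av{e^{-\eta u_j}}^{-1}$.

Let $\theta$ maximize $U_{n'}$, and put $\rho=\rho_{n'}(s)$. By Lemma~\ref{lem:outer}, $a=f_{n'}'(s+i\theta)$ lies in $(0,1]$ and
\[
a\mu_{n'}(\theta)\le a^{1-\zeta}e^{-\zeta\rho/2}\le1-\zeta\rho/4 .
\]
Here we used $\zeta\le1$ and $\rho\le\log4$. Since $a$ is real, $\mathcal B_{n'}(\theta)=a\av{P_s(\theta-\cdot)\mu_{n'}}-\av{\mu_{n'}}$. Jensen's inequality gives $\av{\mu_{n'}}\ge1$. The Poisson integral differs from $\mu_{n'}(\theta)$ by $\lesssim s$, because $\|\mu_{n'}\|_{C^2}\lesssim1$. Hence $\mathcal B_{n'}(\theta)+\zeta\rho/4\lesssim s$.

Write $\bar\rho_n=\rho_n(e_n^\kappa)$. We have $\bar\rho_{n'}\le\rho+e_n^\kappa-e_{n'}^\kappa\le\rho+2e_n^{1/2+\kappa}$. Evaluate \eqref{eq:block} at $\theta$. For $C$ large enough we get $\lambda\le\kappa/2$ and
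\[
(1+2\lambda e_n^{1/2})\bar\rho_{n'}\le\bar\rho_n+\mathcal E_n,\qquad\mathcal E_n\ge0,\qquad\E\mathcal E_n\lesssim e_n^{1/2+\kappa}.
\]
Iterate along $n_0=0$, $n_{k+1}=n_k'$. The ratio $(1+cn')/(1+cn)$ lies between $1+e_n^{1/2}$ and $1+2e_n^{1/2}$. Therefore
\[
\E\sup_k(1+cn_k)^\lambda\bar\rho_{n_k}\lesssim\rho_0+\sum_k(1+cn_k)^\lambda e_{n_k}^{1/2+\kappa}\lesssim\rho_0+c^\kappa .
\]
Finally, $R_j$ increases with $j$. So for $n\le j\le n'$ we have $\rho_j-\bar\rho_{n'}\le e_{n'}^\kappa+\tau_{n'}-\tau_n\lesssim e_n^\kappa$.
\end{proof}

By \eqref{eq:BC} when $\rho_n$ is small, and by \eqref{eq:sigma} otherwise,
\begin{equation}\label{eq:urho}
\|u_n\|_{C^2}\lesssim\rho_n .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:long}\textup{(i)}]
Given $\F_m$, the clusters $(e^{-\tau_m}K_{m+n})_{n\ge0}$ form an ALE process with $c$ replaced by $\gamma_m$. For large $m$, Proposition~\ref{prop:global} applies to this process. So almost surely $\rho_n=O(n^{-\lambda})$. By \eqref{eq:urho} and \eqref{eq:gamma}, $e^{\alpha\tau_n}\sim\alpha cn$. Lemma~\ref{lem:round} and the observation after it complete the proof.
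\end{proof}

\subsection{Instability}
In this subsection, constants may depend on $\alpha,\eta,\sigma$. By \eqref{eq:sigma}, the functions $h_n=\sum_{k\ge2}h_{n,k}z^{-k}$ lie in a fixed normal family on $\mathbb D_0$. Put $y_n=\alpha n\gamma_n$ and $Z_n=(h_n,y_n)$. We regard $Z_n$ as an element of the real Hilbert space $L^2(\{|z|=e^\sigma\})\times\R$, with norm $\|\cdot\|$. Let $\|\cdot\|_{\pm1/2}$ be the corresponding Sobolev norms. For small $\eps_0$ define
\[
\mathcal U=\Bigl\{(h,y):\sup_{|z|\ge e^{\sigma/2}}|h(z)|\le\eps_0,\ |y-1|\le\eps_0\Bigr\}.
\]

For $Z_n\in\mathcal U$, \eqref{eq:loewner} gives
\begin{equation}\label{eq:hinc}
h_{n+1}-h_n=c_{n+1}\bigl(zp_{\theta_{n+1}}h_n'+(zp_{\theta_{n+1}})'-1\bigr)+O(n^{-2}),
\end{equation}
where $p_\theta(z)=p(ze^{-i\theta})$. Given $h$, let $u=\rea h(e^{\sigma+i\cdot})$ and $p^h=\av{p_\cdot\,e^{-\zeta u}}$. Then $\|Z_{n+1}-Z_n\|\le C/n$ and $\E[Z_{n+1}-Z_n\mid\F_n]=n^{-1}W(Z_n)+O(n^{-2})$, with
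\[
W(h,y)=\left(\frac{y\,\bigl(zp^hh'+(zp^h)'-p^h(\infty)\bigr)}{\alpha\av{e^{-\eta u}}},\ \ y-y^2\frac{\av{e^{-\zeta u}}}{\av{e^{-\eta u}}}\right).
\]
To first order, $p^h(z)=1-\zeta h(e^\sigma z)$. So the linearization $L$ of $W$ at $(0,1)$ is diagonal. It has eigenvalue $-1$ on the $y$ coordinate. As in \cite{NST24}, its eigenvalue on $z^{-k}$ is
\[
\lambda_k=\alpha^{-1}\bigl(-k+\zeta(k-1)e^{-k\sigma}\bigr).
\]
Some $\lambda_k$ is positive exactly when $\zeta>\zeta_c(\sigma)$.

For $Z,\tilde Z\in\mathcal U$ we have
\begin{equation}\label{eq:remainder}
\|W(Z)-W(\tilde Z)-L(Z-\tilde Z)\|_{-1/2}\le C\eps_0\|Z-\tilde Z\|_{1/2}.
\end{equation}
To see this, note that $p_\theta$ is smooth on $|z|=e^\sigma$. So on this circle $p^h-p^{\tilde h}$ has $C^2$ norm at most $C\|h-\tilde h\|$, and it differs from its linearization by at most $C\eps_0\|h-\tilde h\|$ in $C^2$. The only terms in \eqref{eq:remainder} that differentiate $h-\tilde h$ are products of $(h-\tilde h)'$ with functions of $C^1$ norm $O(\eps_0)$. Multiplication by such a function has norm $O(\eps_0)$ on $H^{-1/2}$.

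\begin{lemma}\label{lem:escape}
Let $\zeta>\zeta_c(\sigma)$. There are $\eps_0,c_0>0$ such that, for all large $n$,
\[
\P(Z_j\in\mathcal U\text{ for all }j\ge n\mid\F_n)\le1-c_0 .
\]
\end{lemma}
\begin{proof}
Let $\tilde Z$ be a conditionally independent copy of the process, started from the same state at time $n$. Put $D_j=Z_j-\tilde Z_j$, and stop when either copy leaves $\mathcal U$. Below, $c'>0$ is a constant that may decrease from line to line.

Write $D=D^++D^-$, where $D^+$ is the projection on the finitely many modes with $\lambda_k>0$. At $h_n=0$, the coefficient of $z^{-k}$ in the bracket in \eqref{eq:hinc} is $-2(k-1)e^{ik\theta_{n+1}}$. So for small $\eps_0$, the increment of $D_j^+$ has conditional variance at least $c'j^{-2}$. Define the quadratic form $Q(D)=\|D^+\|^2-\beta\|D^-\|^2$. We fix $\beta>0$ so small that $\E[Q(D_{j+1}-D_j)\mid\F_j]\ge c'j^{-2}$, where $\F_j$ now includes both copies.

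Fix $\kappa>0$ smaller than every positive $\lambda_k$. Since $\lambda_k\sim-k/\alpha$, a mode-by-mode check gives $2Q(D,LD)-\kappa Q(D)\ge c'\|D\|_{1/2}^2$. Set
\[
\xi_j=Q(D_{j+1})-(1+\kappa/j)Q(D_j).
\]
For $\eps_0$ small enough, \eqref{eq:remainder} and $\|D_j\|\le C\eps_0$ give
\[
\E[\xi_j\mid\F_j]\ge c'\Bigl(\frac{\|D_j\|^2}j+\frac1{j^2}\Bigr),\qquad|\xi_j|\le C\Bigl(\frac{\|D_j\|}j+\frac1{j^2}\Bigr).
\]

Let $w_j=n\prod_{i=n}^{j-1}(1+\kappa/i)^{-1}$. The process $w_jQ(D_j)$ starts at $0$ and has increments $w_{j+1}\xi_j$. Since $w_{j+1}\le j$, these increments are bounded, and their squares are at most $C$ times their conditional means. Hence, for a small fixed $\vartheta>0$,
\[
\E[e^{-\vartheta w_{j+1}\xi_j}\mid\F_j]\le e^{-c'w_{j+1}/j^2}.
\]
So $\exp\bigl(-\vartheta w_jQ(D_j)+c'\sum_{n\le i<j}w_{i+1}/i^2\bigr)$ is a supermartingale up to the stopping time. If neither copy leaves $\mathcal U$, then $w_jQ(D_j)\to0$. By Fatou's lemma, this event has probability at most $\exp(-c'\sum_{i\ge n}w_{i+1}/i^2)$. The sum is bounded below uniformly in $n$, because $w_{i+1}\ge e^{-\kappa}n$ for $n\le i<2n$. The probability that neither copy leaves is the square of the probability in the lemma.
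\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:long}\textup{(ii)}]
By Lemma~\ref{lem:escape} and L\'evy's zero--one law, almost surely $Z_n\notin\mathcal U$ infinitely often. Choose $\eps_1>0$ much smaller than $\eps_0$. If $|h_n|\le\eps_1$ on $\{|z|\ge e^{\sigma/2}\}$ for all large $n$, then \eqref{eq:gamma} gives $Z_n\in\mathcal U$ for all large $n$. So almost surely this bound on $h_n$ fails infinitely often. By the Carath\'eodory kernel theorem, there is $\delta>0$ such that the bound holds whenever $e^{-\tau_n}K_n$ is within Hausdorff distance $\delta$ of a closed disc.
\end{proof}

\section{Harmonic measure paths and infinite arms}\label{S.arms}
In this section we prove Theorem~\ref{thm:arms}. We assume $\alpha>0$ and $0<\zeta\le1$.

\subsection{The boundary flow and the number of ends}
By \eqref{eq:slit}, a harmonic measure path evolves by
\begin{equation}\label{eq:path}
X_{n+1}=X_n+\Delta_{c_{n+1}}(X_n-\theta_{n+1}),\qquad\Delta_c(x)=2\arccos\bigl(e^{-c/2}\cos(x/2)\bigr)-x .
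\end{equation}
Here $0<x<2\pi$, and $\Delta_c$ is extended to an odd $2\pi$-periodic function. An arc evolves through the paths of its endpoints. It \emph{receives} particle $n+1$ if it contains $\theta_{n+1}$ at time $n$. An arc started at time $m$ receives exactly those later particles whose ancestral line enters $K_m$ through that arc.

For $c\le1$ and $0<|x|\le\pi$, the explicit formula gives
\begin{equation}\label{eq:Delta}
|\Delta_c|+c|\partial_c\Delta_c|+c^2|\partial_c^2\Delta_c|\le\frac{Cc}{\sqrt c+|x|},\qquad1+\Delta_c'(x)=\Bigl(1+\frac{e^c-1}{\sin^2(x/2)}\Bigr)^{-1/2}.
\end{equation}
Moreover $\Delta_c\ge0$ on $(0,\pi]$, and $\Delta_c\ge\sqrt c/C$ on $(0,2\sqrt c]$. As $c\to0$, we have $c^{-1/2}\Delta_c(\sqrt c\,y)\to\sqrt{y^2+4}-y$ for $y>0$, and therefore
\begin{equation}\label{eq:variance}
\av{\Delta_c^2}\sim\frac{16}{3\pi}c^{3/2}.
\end{equation}
Let $b_n(x)=\E[\Delta_{c_{n+1}}(x-\theta_{n+1})\mid\F_n]$ be the drift.

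\begin{lemma}\label{lem:drift}
If all possible values of $c_{n+1}$ are at most $1$, then $\|b_n\|_{C^1}\lesssim\gamma_n\rho_n$.
\end{lemma}
\begin{proof}
Put $\Psi(t,y)=e^{-\eta t}\Delta_{\gamma_ne^{-\alpha t}}(y)$. Then
\[
\av{e^{-\eta u_n}}\,b_n(x)=\frac1{2\pi}\int_{-\pi}^\pi\Psi(u_n(x-y),y)\,dy .
\]
For $t$ in the range of $u_n$, \eqref{eq:Delta} shows that $\Psi$ and its first two $t$-derivatives are $\lesssim\gamma_n/|y|$. They are odd in $y$. So we may subtract $\Psi(u_n(x),y)$ from the integrand. After differentiating in $x$, we may subtract $\partial_t\Psi(u_n(x),y)u_n'(x)$. Both resulting integrands are $\lesssim\gamma_n\|u_n\|_{C^2}$. Now apply \eqref{eq:urho}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arms}\textup{(i)}]
Here constants may depend on all the parameters and the seed. The angles have conditional densities bounded above and below, and $c_n\asymp1/n$.

Fix $m$. Let $E_n$ be the set of angles at which particle $n+1$ would attach directly to $K_m$. By \eqref{eq:Delta}, $1+\Delta_c'\le1$ everywhere, and $1+\Delta_c'\le1/2$ for $|x|\le\sqrt c$. Hence $\E|E_{n+1}|\le(1-n^{-1/2}/C)\E|E_n|$, and $\sum_n\E|E_n|<\infty$. So almost surely only finitely many particles attach directly to each $K_m$. In particular, the tree is locally finite.

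We showed that $\rho_n=O(n^{-\lambda})$ almost surely, so $\sum_n\|b_n\|_\infty<\infty$ by Lemma~\ref{lem:drift}. The martingale part of a path started at time $m$ has total variance $O(m^{-1/2})$. Fix $k$, and divide the circle at time $m$ into $k$ equal arcs. With probability tending to one as $m\to\infty$, all of them keep length at least $\pi/k$ forever. Each then receives infinitely many particles, by the conditional Borel--Cantelli lemma. The particles received by one arc form finitely many locally finite trees. By K\"onig's lemma we obtain $k$ disjoint infinite rays, and hence $k$ distinct ends.
\end{proof}

\subsection{The Brownian limit}
From now on $K_0=B(1)$ and $c\to0$ with $\sigma\ge c^{q_0}$. By Proposition~\ref{prop:global}, \eqref{eq:urho} and Lemma~\ref{lem:drift}, we can choose $q_0>0$ such that, with probability tending to one,
\begin{equation}\label{eq:good}
\sup_n\|u_n\|_\infty\le c^{\kappa/4},\qquad\sum_n\|b_n\|_{C^1}\le c^{\kappa/4}.
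\end{equation}
From the first $n$ at which $\|u_n\|_\infty$ or $\sum_{j\le n}\|b_j\|_{C^1}$ exceeds $c^{\kappa/4}$, let us attach particles as if $u_n$ were zero. The drift then vanishes. This changes the process with probability $o(1)$, so we may assume that \eqref{eq:good} holds surely. Put
\[
\ell=c^{1/4},\qquad s_n=\Bigl(\frac c{1+\alpha cn}\Bigr)^{1/2}.
\]
Uniformly in $n$, the angles have density $(1+o(1))/(2\pi)$, and $c_{n+1}=(1+o(1))s_n^2$ by \eqref{eq:gamma}. Constants below do not depend on $c$ or $\sigma$.

\begin{proof}[Proof of Theorem~\ref{thm:arms}\textup{(ii)}]
Let $Y_0=0$ and $Y_{n+1}=Y_n+b_n(Y_n)$. We use the martingale argument of \cite{NT15} and \cite[Proposition 3.1]{CLPZ}. The martingale parts of $\ell^{-1}X^i_{\lfloor t/c\rfloor}$ have jumps $O(\ell)$. By \eqref{eq:variance}, their brackets converge to $v(t)-v(t_i)$. By \eqref{eq:good} and Gronwall's inequality, $\ell^{-1}(X^i-Y)$ differs from $x_i$ plus this martingale by $o(1)$ in probability. So the processes are tight, and their limits are continuous martingales with these brackets.

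By \eqref{eq:Delta}, $\av{|\Delta_c(\cdot)\Delta_c(\cdot+d)|}=o(c^{3/2})$ uniformly for $\delta\ell\le|d|\le\pi$, for each fixed $\delta>0$. Hence two limit paths have zero covariation while they are apart. Paths do not cross, and a non-negative continuous martingale is absorbed at zero. So two limit paths agree after they meet. This characterizes coalescing Brownian motions.
\end{proof}

\subsection{The number of infinite arms}
Let $D_n$ be the length of an arc started at time $0$, and write $\nabla D_n=D_{n+1}-D_n$. By \eqref{eq:good}, $\E[\nabla D_n\mid\F_n]=\beta_nD_n$ with $\sum_n|\beta_n|\le c^{\kappa/4}$. So $D_n$ is within a factor $1+o(1)$ of the martingale $D_n\prod_{j<n}(1+\beta_j)^{-1}$. In particular, for stopping times $T\ge n$,
\begin{equation}\label{eq:mart}
\E[D_T;\,T<\infty\mid\F_n]\le2D_n,\qquad\E\Bigl[\sum_{j\ge n}|\beta_j|D_j\Bigm|\F_n\Bigr]\le2c^{\kappa/4}D_n .
\end{equation}
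From \eqref{eq:Delta}, treating separately the case where the arc receives the particle,
\begin{equation}\label{eq:jumps}
|\nabla D_n|\le Cs_n,\qquad\E[(\nabla D_n)^2\mid\F_n]\le Cs_n^2\min(D_n,s_n).
\end{equation}
We first bound the time that the arc spends at small lengths.

\begin{lemma}\label{lem:occupation}
If $Cs_n\le r\le1$, then $\sum_{j\ge n}s_j^3\,\E[D_j;\,D_j\le r\mid\F_n]\le Cr^2D_n$.
\end{lemma}
\begin{proof}
Let $g(x)=x^3$ on $[0,2r]$, continued linearly as a convex $C^1$ function. Then $0\le g'\le12r^2$. Suppose $D_j\le r$. With probability at least $\min(D_j,s_j)/C$, the next particle lands in the arc within distance $s_j$ of its left endpoint. In that case $\nabla D_j\ge s_j/C$, and
\[
g(D_{j+1})-g(D_j)-g'(D_j)\nabla D_j=(\nabla D_j)^2(3D_j+\nabla D_j)\ge s_j^2\max(D_j,s_j)/C .
\]
The left side is always non-negative. Therefore
\[
\E[g(D_{j+1})-g(D_j)\mid\F_j]\ge C^{-1}s_j^3D_j\mathbf 1_{\{D_j\le r\}}-12r^2|\beta_j|D_j .
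\]
Sum over $j$, and use $g(x)\le12r^2x$ and \eqref{eq:mart}.
\end{proof}

Let $\mathcal I$ be the event that the arc receives infinitely many particles.

\begin{lemma}\label{lem:survival}
We have $\P(\mathcal I\mid\F_n)\le CD_n/\sqrt{s_n}$ and $\P(\mathcal I^c\mid\F_n)\le Cs_n/D_n^2$.
\end{lemma}
\begin{proof}
All expectations are conditional on $\F_n$. By \eqref{eq:jumps}, the martingale has remaining variance at most $C\sum_{j\ge n}s_j^3\le Cs_n$. If $\inf_jD_j>0$, then $\mathcal I$ occurs almost surely. So Doob's inequality gives the second bound.

For the first, let $n_k=n+\lceil(2^k-1)s_n^{-2}\rceil$ and $r_k=\delta\sqrt{s_{n_k}}$, with $\delta>0$ small and fixed. Then $r_k\asymp\delta2^{-k/4}\sqrt{s_n}$ and $\sum_{n_k\le j<n_{k+1}}s_j^3\asymp s_{n_k}$. Let $T$ be the first $j\ge n$ with $D_j>r_k$, where $k$ is such that $n_k\le j<n_{k+1}$. Put $m_k=\E[D_{n_k};\,T\ge n_k]$. For each $j$ in the $k$th block, \eqref{eq:mart} gives
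\[
m_{k+1}\le2\E[D_j;\,D_j\le r_k,\ T\ge n_k].
\]
Multiply by $s_j^3$ and sum over the block. Lemma~\ref{lem:occupation} yields $m_{k+1}\le C\delta^2m_k\le m_k/4$ for suitable $\delta$. The expected number of particles received between times $n$ and $T$ is at most $C\sum_k(n_{k+1}-n_k)m_k<\infty$. So $T<\infty$ almost surely on $\mathcal I$. Finally,
\[
\P(T<\infty)\le\sum_k2m_k/r_k\le CD_n/\sqrt{s_n}.\qedhere
\]
\end{proof}

The next estimate is uniform down to arcs much shorter than a particle. Let $\mathcal N$ be a standard normal variable.

\begin{lemma}\label{lem:heat}
Fix $t>0$ and a smooth odd function $g$ that is bounded together with each of its derivatives. Uniformly over initial arcs with $y=D_0/\ell\le1$,
\[
\E g(D_{\lfloor t/c\rfloor}/\ell)=\E g\bigl(y+\sqrt{2v(t)}\,\mathcal N\bigr)+o(1)\,y .
\]
\end{lemma}
\begin{proof}
Let $\psi(r,x)=\E g(x+\sqrt{2v(t)-2v(r)}\,\mathcal N)$, so that $\partial_r\psi+v'(r)\partial_x^2\psi=0$. The derivatives of $\psi$ are bounded. Since $\psi$ is odd in $x$, the derivatives $\partial_r\psi$, $\partial_r^2\psi$ and $\partial_x^2\psi$ are $O(|x|)$.

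Apply Taylor's formula to the conditional mean increment of $\psi(cj,D_j/\ell)$. The term containing $\beta_j$ contributes $o(1)y$ in total, by \eqref{eq:mart}. By \eqref{eq:jumps}, the other terms are always $O(c\min(1,D_j/\ell))$.

Fix $\delta>0$. If $\delta\ell<D_j\le\pi$, then \eqref{eq:Delta} and \eqref{eq:variance} give $\E[(\nabla D_j/\ell)^2\mid\F_j]=(2+o(1))v'(cj)c$. The leading terms then cancel, and what remains is $o(1)cD_j/\ell$. If $D_j>\pi$, the bound $O(c)$ is already $o(1)cD_j/\ell$. By \eqref{eq:mart}, these two cases contribute $o(1)y$. By Lemma~\ref{lem:occupation}, the remaining case contributes at most
\[
\frac{Cc}\ell\sum_{j\le t/c}\E[D_j;\,D_j\le\delta\ell]\le C\delta^2y .
\]
Let $c\to0$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arms}\textup{(iii)}]
\textbf{Step 1: one arc.} Let $\chi$ be smooth, odd and non-decreasing, with $\chi=1$ on $[1,\infty)$. Let $\chi_1(x)=x(1+x^2)^{-3/2}$. For $t\ge1$ put $\xi=t^{1/4}D_{\lfloor t/c\rfloor}/\ell$. Lemma~\ref{lem:survival} gives $\E|\mathbf 1_{\mathcal I}-\chi(\xi)|\le C\E\chi_1(\xi)$.

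For odd $g$, the Gaussian expectation in Lemma~\ref{lem:heat} is the integral of $g$ over $(0,\infty)$ against the heat kernel killed at $0$. That kernel is at most $Cy$, uniformly for $t\ge1$. Applying the lemma to $\chi_1(t^{1/4}\cdot)$, we obtain
\begin{equation}\label{eq:approx}
\E|\mathbf 1_{\mathcal I}-\chi(\xi)|\le(Ct^{-1/4}+o(1))y .
\end{equation}
Now apply it to $\chi(t^{1/4}\cdot)$, and let $t\to\infty$ after $c\to0$. Uniformly for $y\le1$,
\begin{equation}\label{eq:onearc}
\P(\mathcal I)=\Pi(y)+o(1)\,y,\qquad\Pi(y)=\P\bigl(\sqrt{2v(\infty)}\,|\mathcal N|<y\bigr).
\end{equation}
As $y\to0$, we have $2\pi\Pi(y)/y\to A:=2\pi/\sqrt{\pi v(\infty)}=\pi\sqrt{3\alpha/8}$.

\smallskip
\noindent\textbf{Step 2: the mean.} Divide the unit circle into equal arcs of length $(1+o(1))y\ell$. Let $N_y$ be the number of arcs for which $\mathcal I$ occurs. The seed has finitely many children, and they attach at distinct points. So $N_y\le N$, and for fixed $c$ we have $N_y\to N$ as the mesh tends to zero. Fatou's lemma and \eqref{eq:onearc} give
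\begin{equation}\label{eq:mean}
\limsup_{c\to0}\ell\,\E N\le A .
\end{equation}

\smallskip
\noindent\textbf{Step 3: concentration.} Fix $y$, $t$ and $d_0>0$. By the proof of Lemma~\ref{lem:heat}, $\chi(\xi)$ is the sum of a constant, a martingale and a remainder that tends to $0$ in $L^2$. The martingale increments are centred versions of variables of size $O(|\nabla D_j|/\ell)$.

Consider two arcs at distance at least $d_0$, with lengths $D_j$ and $\tilde D_j$. With probability $1-o(1)$ they remain at distance at least $d_0/2$. While they do, $\E[|\nabla D_j\nabla\tilde D_j|\mid\F_j]=o(c^{3/2})$ by \eqref{eq:Delta}. This quantity is always $O(c^{3/2})$, and each $\E[|\nabla D_j|\mid\F_j]$ is $O(c\log(1/c))$. Summing over $j\le t/c$ and dividing by $\ell^2$ shows that the two variables $\chi(\xi)$ have covariance $o(1)$.

Since $d_0$ is arbitrary, $\ell$ times the sum of $\chi(\xi)$ over all arcs has variance $o(1)$. By \eqref{eq:approx} and \eqref{eq:onearc}, it follows that $\ell N_y\to2\pi\Pi(y)/y$ in $L^1$. With $N\ge N_y$ and \eqref{eq:mean}, this gives
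\[
\limsup_{c\to0}\E|\ell N-A|\le2\,|A-2\pi\Pi(y)/y| .
\]
Letting $y\to0$ completes the proof.
\end{proof}

\begin{thebibliography}{CGGK93}

\bibitem[BH99]{BH} M.~R. Bridson and A.~Haefliger. \emph{Metric Spaces of Non-Positive Curvature}. Springer, 1999.

\bibitem[CLPZ26]{CLPZ} G.~Chen, X.~Li, E.~B. Procaccia and Y.~Zong. A Brownian web invariance principle: Localized disturbance flows and Hastings--Levitov(0). arXiv:2611.22175, 2026.

\bibitem[CGGK93]{CGGK} J.~T. Cox, A.~Gandolfi, P.~S. Griffin and H.~Kesten. Greedy lattice animals I: Upper bounds. \emph{Ann. Appl. Probab.} 3 (1993), 1151--1169.

\bibitem[Eke74]{Ek} I.~Ekeland. On the variational principle. \emph{J. Math. Anal. Appl.} 47 (1974), 324--353.

\bibitem[HL98]{HL} M.~B. Hastings and L.~S. Levitov. Laplacian growth as one-dimensional turbulence. \emph{Physica D} 116 (1998), 244--252.

\bibitem[JST15]{JST} F.~Johansson Viklund, A.~Sola and A.~Turner. Small-particle limits in a regularized Laplacian random growth model. \emph{Comm. Math. Phys.} 334 (2015), 331--366.

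\bibitem[Kes87]{Kes} H.~Kesten. How long are the arms in DLA? \emph{J. Phys. A} 20 (1987), L29--L33.

\bibitem[LT19]{LT} G.~Liddle and A.~Turner. Scaling limits and fluctuations for random growth under capacity rescaling. arXiv:1907.09321, 2019.

\bibitem[NST23]{NST23} J.~Norris, V.~Silvestri and A.~Turner. Scaling limits for planar aggregation with subcritical fluctuations. \emph{Probab. Theory Related Fields} 185 (2023), 185--250.

\bibitem[NST24]{NST24} J.~Norris, V.~Silvestri and A.~Turner. Stability of regularized Hastings--Levitov aggregation in the subcritical regime. \emph{Comm. Math. Phys.} 405 (2024), article 74.

\bibitem[NT12]{NT12} J.~Norris and A.~Turner. Hastings--Levitov aggregation in the small-particle limit. \emph{Comm. Math. Phys.} 316 (2012), 809--841.

\bibitem[NT15]{NT15} J.~Norris and A.~Turner. Weak convergence of the localized disturbance flow to the coalescing Brownian flow. \emph{Ann. Probab.} 43 (2015), 935--970.

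\bibitem[Pem90]{Pem} R.~Pemantle. Nonconvergence to unstable points in urn models and stochastic approximations. \emph{Ann. Probab.} 18 (1990), 698--712.

\bibitem[Pom75]{Pom} Ch.~Pommerenke. \emph{Univalent Functions}. Vandenhoeck \& Ruprecht, 1975.

\bibitem[RZ05]{RZ} S.~Rohde and M.~Zinsmeister. Some remarks on Laplacian growth. \emph{Topology Appl.} 152 (2005), 26--43.

\bibitem[STV19]{STV} A.~Sola, A.~Turner and F.~Viklund. One-dimensional scaling limits in a planar Laplacian random growth model. \emph{Comm. Math. Phys.} 371 (2019), 285--329.

\end{thebibliography}
\end{document}
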